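\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Finiteness in the Cecotti--Vafa classification]{Finiteness of integral Stokes matrices of regular $tt^*$ structures, and the Cecotti--Vafa classification problem}
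\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Semisimple Frobenius manifolds are classified by Stokes matrices, which depend on continuous parameters. Cecotti and Vafa proposed to select the geometric ones by two conditions: the Stokes matrix is integral, and the associated solution of the $tt^*$ equations is regular along a whole ray. We prove that in every rank $n$ these conditions leave only finitely many orbits of the braid group. There is no assumption on the central charge or on the position of the canonical coordinates. We also prove that tame functions and Lefschetz pencils with $n$ critical points, on algebraic varieties of all dimensions, have only finitely many Seifert matrices up to mutation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Stokes matrices as moduli. }A semisimple Frobenius manifold is recovered locally from its monodromy data by a Riemann--Hilbert--Birkhoff problem \cite{Dub96}. G.\,Cotti extended this classification to homogeneous flat $F$-manifolds \cite{Cot}. For a Frobenius manifold of dimension $n$, the main datum is a unipotent upper triangular Stokes matrix $S$. Analytic continuation in the canonical coordinates $\bu=(u^1,\dots,u^n)$, together with changes of signs, acts on $S$ through the group $\mathcal B_n\ltimes\{\pm1\}^n$. We call the orbits \emph{braid orbits}.

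There are $\frac12(n^2-n)$ continuous moduli, and most of their values have no geometric meaning. In singularity theory $S$ is a Seifert matrix. In quantum cohomology it is expected to be the Euler matrix of an exceptional collection. In both cases $S$ belongs to the set $U_n(\Z)$ of integral unipotent upper triangular matrices, and one would like to know which matrices occur.

\vskip2mm
\noindent{\bf The program of Cecotti and Vafa. }A real Stokes matrix also determines a solution of the $tt^*$ equations \cite{Dub93}. Let $\bu$ have pairwise distinct entries. The solution is smooth and positive definite at $r\bu$ for large $r$, but it may become singular as $r$ decreases. We call $(\bu,S)$ \emph{regular} if the solution is smooth and positive definite at $r\bu$ for all $r>0$.

S.\,Cecotti and C.\,Vafa \cite{CV93} proposed to classify massive $N=2$ theories with $n$ vacua by classifying the regular integral Stokes matrices up to braids. They observed that regularity forces the eigenvalues of $S^{-1}S^T$ to be roots of unity, and they studied this Diophantine condition for small $n$. The condition alone does not give a finite list. For instance, the matrices
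\[
\begin{pmatrix}1&2&m\\0&1&m\\0&0&1\end{pmatrix},\qquad m\geq3,
\]
all have monodromy eigenvalues $1,-1,-1$. They lie in distinct braid orbits, since the $2\times2$ minors of $S+S^T$ have greatest common divisor $m^2-4$.

\vskip2mm
\noindent{\bf Results. }We prove that the classification problem has a finite answer in every rank.

\begin{thm}[Cf. Proposition \ref{ttHodge} and Theorem \ref{final}]\label{thA}
For every $n$, the matrices $S\in U_n(\Z)$ such that $(\bu,S)$ is regular for some $\bu$ form finitely many braid orbits.
\end{thm}

The same proof gives a geometric statement, in which neither the variety nor its dimension is fixed. Tame functions are defined in Section \ref{sectame}.

\begin{thm}[Cf. Proposition \ref{tameHodge} and Theorem \ref{final}]\label{thB}
For every $n$, the Seifert matrices of all tame Morse functions with $n$ critical points on smooth complex algebraic varieties form finitely many braid orbits. This includes all Lefschetz pencils with $n$ singular members on smooth projective varieties.
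\end{thm}

The proof is by contradiction. It gives no bound on the number of orbits.

\vskip2mm
\noindent{\bf Earlier work. }M.\,Guest, A.\,Its and C.-S.\,Lin listed the regular solutions with integral Stokes data for several $tt^*$-Toda systems \cite{GL,GIL}. There $\bu$ is a regular polygon and $S$ depends on two parameters. For $n=4$, Y.-W.\,Fan and J.\,P.\,Whang proved that there are finitely many integral braid orbits with a given monodromy polynomial without multiple roots \cite{FW}. C.\,Sabbah proved that the Fourier--Laplace transform of a variation of Hodge structure is regular \cite{Sab08}. We use the opposite implication.

After this step, the problem concerns integral variations of Hodge structure on $\C\setminus\{u^1,\dots,u^n\}$. For fixed $\bu$, finiteness follows from a theorem of P.\,Deligne, who asked what happens when the curve moves \cite[3.13]{Del87}. P.\,Engel and S.\,Tayou answered the question for $\Q$-anisotropic monodromy groups \cite{ET}. We follow them in cutting a degenerating curve into thick parts and long cylinders. Their hypothesis excludes nontrivial unipotent monodromy, which already appears when a cluster of canonical coordinates forms a copy of the quantum cohomology of $\mathbb P^1$. Most of this paper is devoted to a bound on traces without that hypothesis, Theorem \ref{traces}.

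\vskip2mm
\noindent{\bf Method. }It is well known that a variation of Hodge structure is a critical point of the energy as a function of the monodromy. Suppose that some entries of the monodromy, written in reduced bases of the lattice, are large. We construct an infinitesimal deformation which enlarges these entries and fixes all the others. It exists because a nonzero integer cannot be small. The deformation increases the energy, which is a contradiction. The resulting bound on the entries allows us to shorten the long cylinders without changing the monodromy, until Deligne's argument applies.

The tools include Schmid's approximation by nilpotent orbits \cite{Sch73}, the flag of short vectors of a lattice, as in \cite{Gra84}, and A.\,Robinson's valued field \cite{Lux76}.

\vskip2mm
\noindent{\bf Structure of the paper. }Section \ref{sec2} passes from Stokes matrices to variations of Hodge structure. Section \ref{sec3} states the bound on traces and sets up its proof. Section \ref{sec4} studies the lattice along a long cylinder. Section \ref{sec5} contains the variational argument. In Section \ref{sec6} we shorten the cylinders and deduce the main theorems.

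\section{Stokes matrices and variations of Hodge structure}\label{sec2}

\subsection{Complex variations of Hodge structure}
By a \emph{variation} we mean a polarized complex variation of Hodge structure $V=\bigoplus V^p$ of rank $r$ on a Riemann surface \cite{Del87,Sim92}. By shifting summands, we may assume that $0\leq p\leq r$. Denote by $h$ the Hodge metric and by $\theta$ the Higgs field. Adjoints, and the scalar product $\langle X,Y\rangle=\tr(XY^*)$, refer to $h$. Put $\psi=\theta+\theta^*$, so that $\psi=-\frac12h^{-1}dh$ in a flat frame. Let $K$ act on $V^p$ as $-ip$. We use the following standard facts; see \cite{Gri70,Del87,SS}.

\begin{enumerate}
\item[(H1)] The norm of $\psi$, and the Lipschitz constant of the period map, are bounded in the Poincar\'e metric by a constant depending only on $r$.
\item[(H2)] In a flat frame, and for a holomorphic coordinate $x+iy$, we have
\[
dK=*\psi=\psi_x\,dy-\psi_y\,dx,\qquad \|\psi_x\|=\|\psi_y\|.
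\]
These identities hold because $\theta$ lowers $p$ by one.
\item[(H3)] The function $\log\|v\|$ is subharmonic for every flat section $v$.
\item[(H4)] On an algebraic curve the monodromy is semisimple, and each of its summands carries a variation. A variation extends across a puncture with trivial monodromy.
\end{enumerate}

\subsection{Pairs of Hodge type}
A Stokes or Seifert matrix $S$ is always taken with respect to a distinguished system of paths ending at $u^1,\dots,u^n$. The system gives generators of the fundamental group of $\C_{\bu}:=\C\setminus\{u^1,\dots,u^n\}$. The two \emph{Picard--Lefschetz systems} of $(\bu,S)$ are the integral local systems on $\C_{\bu}$ in which these generators act by
\[
M_j(v)=v-\big((S\pm S^T)v\big)_j\,e_j,\qquad v\in\Z^n.
\]
Changing the distinguished system replaces $S$ by another matrix of its braid orbit, and leaves the local systems unchanged \cite{AGV}. Sign conventions vary, but we only use the identity
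\begin{equation}\label{PL}
\big|\tr\big((M_j-1)(M_l-1)\big)\big|=S_{jl}^2,\qquad j<l.
\end{equation}

\begin{defn}
A pair $(\bu,S)$ with $S\in U_n(\Z)$ is \emph{of Hodge type} if the semisimplification of one of its Picard--Lefschetz systems carries a variation.
\end{defn}

\subsection{Regular pairs}
The pair $(\bu,S)$ defines a semisimple TERP structure $H$ of weight $0$, that is, a bundle on the $z$-line with a meromorphic connection, a real structure and a pairing \cite[\S10]{HS07}. In this language, $(\bu,S)$ is regular if the structure of $(r\bu,S)$ is pure and polarized for all $r>0$; see \cite{Her03}.

We need two results of T.\,Mochizuki. They are used only in the next proposition.
\begin{enumerate}
\item[(M1)] A wild harmonic bundle on an algebraic curve, with nilpotent residues of the Higgs field, extends uniquely to a polarizable pure twistor $\mathcal D$-module with strict support. The underlying $\mathcal D$-module is the minimal extension of the flat bundle, with Stokes filtrations given by the growth of the norms of flat sections \cite{Moc11a}.
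\item[(M2)] Algebraic mixed twistor $\mathcal D$-modules are stable under inverse image, exponential twist and direct image, compatibly with the same operations on the underlying $\mathcal D$-modules. Their weight-graded pieces are given by harmonic bundles on a Zariski open set \cite{Moc15}.
\end{enumerate}

\begin{prop}\label{ttHodge}
A regular pair with $S\in U_n(\Z)$ is of Hodge type.
\end{prop}

\begin{proof}
Pull $H$ back by $(z,\tau)\mapsto z/\tau$. This gives a variation of TERP structures over $\C^*$, with canonical coordinates $\tau\bu$. Purity and positivity depend only on $|\tau|$ \cite[\S4]{HS07}. By regularity we therefore obtain a harmonic bundle $(\mathcal E,\bar\partial,\vartheta,h)$ on $\C^*$ \cite{Her03}. Up to a common sign, the eigenvalues of $\vartheta$ are $u^jd\tau$. So (M1) applies and gives a twistor $\mathcal D$-module $\mathcal T$.

For $\tau\to\infty$, the solution of the Riemann--Hilbert problem which defines $h$ tends to the identity \cite{Dub93}; see also \cite{Moc11b}. The growth filtrations are therefore the Stokes filtrations of $H$. Thus $\mathcal T$ has underlying connection $H$, in the variable $\tau=1/z$.

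Let $\widehat{\mathcal T}$ be the Fourier transform of $\mathcal T$. It is obtained by pulling back to $\C_\tau\times\C_w$, twisting by $e^{\tau w}$, and taking the direct image to $\C_w$. By \cite{BJL81,Mal91}, the underlying $\mathcal D$-module is regular. Its local system is the Picard--Lefschetz system of $(\bu,S)$, up to constant constituents.

Let $|c|=1$. The rotation $z\mapsto cz$ of the twistor parameter commutes with the operations in (M1) and (M2), and multiplies Higgs fields by $c$. It has the same effect on $\mathcal T$ as a rotation of $\tau$, because our variation depends only on $z/\tau$. This is also true of the exponential twist, with the same rotation of $\tau$. A rotation of $\tau$ does not change the direct image. Hence each weight-graded piece of $\widehat{\mathcal T}$ is generically a harmonic bundle which is isomorphic to the one obtained by multiplying its Higgs field by $c$.

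Take $c$ of infinite order. The eigenspaces of a unitary such isomorphism give a Hodge decomposition, as in \cite[Lemma 4.1]{Sim92}. The proposition follows from (H4).
\end{proof}

\subsection{Tame functions}\label{sectame}
Let $X$ be a smooth complex algebraic variety of dimension $d$. Let $f\colon X\to\C$ be a regular function with $n$ critical points, all nondegenerate, with distinct critical values $u^j$. We call $f$ \emph{tame} if, away from small balls around the critical points, it is a locally trivial topological fibration over all of $\C$. Proper functions and convenient nondegenerate Laurent polynomials have this property. A Lefschetz pencil gives a proper function after blowing up the base locus and removing a smooth member. A distinguished basis of thimbles defines the Seifert matrix $S\in U_n(\Z)$.

\begin{prop}\label{tameHodge}
The pair $(\bu,S)$ of a tame function is of Hodge type.
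\end{prop}

\begin{proof}
The groups $H_d(X,f^{-1}(w);\Z)$ form a Picard--Lefschetz system of $(\bu,S)$ \cite{AGV}. On a Zariski open set they carry a graded-polarizable variation of mixed Hodge structure \cite{Sai90}. Pass to the weight-graded pieces and apply (H4).
\end{proof}

\section{Degenerating surfaces}\label{sec3}

\subsection{The bound on traces}
Fix finitely many compact surfaces with boundary $P_v$, and a pairing of some of their boundary circles. Equip each $P_v$ with a smoothly convergent sequence of conformal structures, standard near the boundary. Join each pair $e$ of circles by a flat cylinder $(\R/\Z)\times[0,\ell_{e,k}]$, with $\ell_{e,k}\geq1$. Attach a cusp $(\R/\Z)\times[0,\infty)$ to each remaining circle.

If the resulting surfaces $\Sigma_k$ are connected and hyperbolic, we call them a \emph{degenerating sequence}. Stretching the cylinders identifies their fundamental groups with one group $\pi$.

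\begin{thm}\label{traces}
Let $\rho_k\colon\pi\to GL_r(\Z[i])$ be the monodromy of a variation on $\Sigma_k$. Then for every $\gamma\in\pi$ the sequence $\tr\rho_k(\gamma)$ is bounded.
\end{thm}

The proof ends in Section \ref{sec6}. Assume that $|\tr\rho_k(\gamma)|\to\infty$ along a subsequence. We may suppose that $\rho_k$ modulo $3$ does not depend on $k$, and pass to the finite cover on which it is trivial. After absorbing cylinders of bounded length into the $P_v$, this is again a degenerating sequence. Some power of $\gamma$ in the cover still has unbounded trace. By (H4) we may pass to a summand. So we assume that
\[
\rho_k\equiv1\bmod3,\qquad \rho_k\ \text{is irreducible over }\Q(i).
\]

\subsection{Shortest cylinders}
Fix $k$, keep $\rho_k$, its polarization and the pieces $P_v$, and let the lengths $\ell_e\geq1$ vary. Put $L=\max_e\ell_e$. Let $P_v^+$ be the union of $P_v$, its cusps, and the nearest two thirds of each adjacent cylinder.

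Call $(\ell_e)$ \emph{admissible} if $\rho_k$ carries a variation on each $P_v^+$, such that on the middle third of each cylinder the two period maps are at distance at most
\[
\varepsilon(L):=\exp\big(-(\log L)^3\big).
\]
The original lengths are admissible. Replace them by admissible lengths for which $L=L_k$ is within $1$ of its infimum.

By (H1), $\psi$ is bounded on $P_v$. On the nearer half of a cylinder, and on a cusp, we have
\begin{equation}\label{schwarz}
\|\psi\|\leq C/(1+y),
\end{equation}
where $y$ is the distance from $P_v$. If $L_k$ were bounded along a subsequence, then $\gamma$ would move the Hodge metric by a bounded amount, and its trace would be bounded. This is Deligne's argument. Hence $L_k\to\infty$. We shall reach a contradiction by finding shorter admissible lengths.

\subsection{Exponents}
Fix a nonprincipal ultrafilter on the indices. From now on all objects are sequences, limits are taken along the ultrafilter, and $k$ is omitted. The \emph{exponent} of a number or matrix $f$ is
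\[
\ex f:=\lim\frac{\log|f|}{\log L}\in[-\infty,\infty].
\]
We call $f$ \emph{slow} if $\ex f\leq0$, and \emph{null} if $\ex f=-\infty$. Powers of $\log L$ are slow, and $\varepsilon(L)$ is null.

A \emph{point} is a sequence of points. If a strict inequality $\ex f<c$, or an estimate $f=O(1)$, holds at every point, then it holds for the supremum of $|f|$. To see this, apply it to a sequence of almost maximal points. We use this remark without further mention.

\begin{lem}\label{deriv}
The field of complex sequences of exponent $<\infty$, modulo null sequences, has a derivation $D$ with the following properties:
\begin{enumerate}
\item $\ex\big(Df-(\ex f)f\big)<\ex f$ for all $f\neq0$;
\item $Df=0$ if $f$ is a slow sequence of Gaussian integers.
\end{enumerate}
\end{lem}

\begin{proof}
This field, with the valuation $-\ex$, is algebraically closed and spherically complete, with value group $\R$ \cite{Lux76}. A nonzero slow Gaussian integer has exponent exactly $0$. So the slow Gaussian integers generate a trivially valued subfield, which extends to a coefficient field. By Kaplansky's theorem \cite{Kap42}, the whole field is a field of Hahn series $\sum c_aL^a$ over this coefficient field. Put $D\sum c_aL^a=\sum a\,c_aL^a$.
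\end{proof}

\subsection{Cores and arms}
A cylinder is \emph{long} if $\ex\ell_e>0$. Put $y_0=(\log L)^2$. Each long cylinder contains two \emph{finite arms} $y_0\leq y\leq\ell_e/2$, one from each end. Each cusp contains an arm $y_0\leq y\leq L^T$, where the constant $T$ will be fixed below. We discard the rest of the cusp for now.

The components of the complement of the arms, enlarged to overlap them in $y_0\leq y\leq y_0+1$, are the \emph{cores}. On an arm we write $t=\ex y$. It ranges over an interval $[0,l]$. On a core we put $t=0$.

\begin{lem}\label{model}
The monodromy around an arm is $e^N$, with $N$ nilpotent and $\|N\|\leq C/y$. After a change which is null together with its derivatives, the period maps glue to one smooth equivariant map, equal to $e^{(x+iy)N}F_0$ on each arm.
\end{lem}

\begin{proof}
The monodromy $M$ moves the metric at height $y$ by $O(1/y)$. So its eigenvalues tend to the unit circle, and they are roots of unity by Kronecker's theorem. Since $M\equiv1\bmod3$, it is unipotent. Hence $\|M-1\|^2=\tr(M^*M)-r=O(y^{-2})$, which bounds $N$.

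Let $F$ be the period map and let $z$ be a point of height $y$. The map $z'\mapsto e^{-(z'-z)N}F(z')$ is holomorphic and periodic. It stays in a coordinate ball of fixed radius around $F(z)$ on a strip of width $cy$, with $c>0$. Its derivatives at $z$ are therefore $O(e^{-c'y})$, which is null for $y\geq y_0/2$. All Hodge metrics on the truncated surface agree up to factors $L^{O(1)}$, and the matrices $e^{zN}$ have norm $L^{O(1)}$. So $e^{-zN}F(z)$ is constant up to a null error. Now interpolate with cut-off functions. The discrepancies $\varepsilon(L)$ are null, and so are their derivatives, by Cauchy's estimates.
\end{proof}

Null errors play no role before Section \ref{secshort}, and we suppress them. On an arm everything is invariant under translation in $x$ combined with $e^{xN}$. We therefore set $x=0$ and write $'$ for $d/dy$. Then (H2) gives
\begin{equation}\label{ode}
2\psi_x=N+N^*,\qquad K'=\psi_x,\qquad 2\psi_y'=-[N,N^*],\qquad \|N\|^2=2\|\psi_y\|^2.
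\end{equation}

The entries of $h(y)$, and everything obtained from them by Gram--Schmidt orthogonalization, are rational functions of $y$ of bounded degree. They have no poles within distance $cy$ of a point $y$ of the arm, because $h$ changes little on that complex disc. Factoring numerator and denominator gives the following.

\begin{lem}\label{rational}
Let $f$ be such a function, not null. There is a continuous piecewise affine function $\varphi(t)$ with $\ex f(y)\leq\varphi(t)$ at all points. Every interval $[y,2y]$ in the arm contains an interval of length at least $cy$ on which equality holds. Outside finitely many values of $t$, equality holds everywhere, and $y^mf^{(m)}/f$ differs by a term of negative exponent from its value for the monomial $y^{\varphi'(t)}$. \qed
\end{lem}

We call a value of $t$ \emph{generic} if it avoids the exceptional values of the finitely many functions under consideration.

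\subsection{Flags, frames and blocks}
At a point, consider the successive minima of the lattice $\Z[i]^r$ for the metric $h$. Their ratios are $L^{O(1)}$. Indeed, the generators of $\pi$ have norm $L^{O(1)}$, so a larger gap would give an invariant subspace over $\Q(i)$. After rescaling the polarization, the minima have finite exponents.

Let $a_1<a_2<\cdots$ be the distinct exponents. The lattice vectors with norm of exponent at most $a_j$ span a subspace $W_j$. This \emph{flag} is constant and invariant on each core. On an arm it depends only on $t$.

A \emph{frame} is a basis of the lattice adapted to the flag, such that the Gram matrix of each $\Gr_j=W_j/W_{j-1}$ is $L^{2a_j}$ times a slow matrix with slow inverse. Frames exist by reduction theory. Given a frame, let $G$ be the block unipotent matrix which carries its graded pieces to the $h$-orthogonal splitting of the flag.

An endomorphism $X$ decomposes, for the orthogonal splitting, into \emph{blocks} $X_\al\colon\Gr_q\to\Gr_p$, where $\al=(p,q)$. The \emph{depth} of the block is $d_\al=a_q-a_p$. If $\hat X=G^{-1}XG$, then
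\begin{equation}\label{size}
\ex\hat X_\al=\ex\|X_\al\|+d_\al .
\end{equation}
We call this number the \emph{size} of the block. We say that $X$ \emph{lowers} the flag if all its nonzero blocks have positive depth. The depths on the cores and the finite arms are bounded by a constant $C_0$, and we fix $T=2C_0+2$.

Keeping the flag fixed, put $\Om=dG\,G^{-1}$ on a core and $\Om=G'G^{-1}$ on an arm. Differentiating the orthogonality relations shows that $\Om$ is the part of positive depth of $2\psi$, respectively of $2\psi_y$. On an arm, $r!\,N$ is integral and has norm $O(1/y)$, so its blocks have depth at least $t$. For $X$ lowering the flag we get
\begin{equation}\label{pair}
2\tr(X\psi_x)=\langle X,N\rangle,\qquad 2\tr(X\psi_y)=\langle X,\Om\rangle .
\end{equation}

\section{The lattice along an arm}\label{sec4}

\subsection{Large blocks}
On an arm we consider the blocks of $N$ and of $y\Om$. On a core we consider the blocks of $\Om$, measured in the $L^2$ norm. A block is \emph{large} if its size is positive. The \emph{energy} of $N_\al$ is $2\ex\|N_\al\|+t$. The energy of $y\Om_\al$, or of $\Om_\al$ on a core, is $2\ex\|\Om_\al\|+t$. By \eqref{schwarz}, energies are at most $-t$.

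In this section $E\leq0$ is a real number bounding the energies of all large blocks on the cores and arms considered. A \emph{peak} is a large block of energy exactly $E$, on a core or at some point of an arm. Put
\[
t_*=-E,\qquad s=s(t)=\tfrac12(E+t),\qquad \la(d)=\max(0,s+d).
\]
For $t\leq t_*$ we have $s\leq0$, and hence
\begin{equation}\label{super}
\la(d_1)+\la(d_2)\leq\la(d_1+d_2)\qquad(d_1,d_2\geq0).
\end{equation}
The inequality is strict if $s<0$, $d_1>0$, $d_2>0$ and $\la(d_1+d_2)>0$.

At a point with $t\leq t_*$, let $\cR$ be the set of block upper triangular matrices whose block $\al$ has exponent at most $\la_\al:=\la(d_\al)$. Let $\cN\subset\cR$ consist of the matrices whose block $\al$ is zero if $\la_\al=0$, and has exponent $<\la_\al$ otherwise. Let $\La$ be the operator multiplying block $\al$ by $\la_\al$. Define $\cR^x$, $\cN^x$ and $\La$ in the same way for matrices supported in depths $d_\al\geq t$, with $\la_\al:=\la(d_\al-t)$.

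By \eqref{super}, $\cR$ is a ring, $\cR^x$ is a bimodule over it, and a product with a factor in $\cN$ or $\cN^x$ lies in $\cN$ or $\cN^x$. We write $\equiv$ for congruence modulo these sets. Then
\begin{equation}\label{leibniz}
\La(XY)\equiv\La(X)\,Y+X\,\La(Y).
\end{equation}
Indeed, a product of two blocks contributes nothing to the difference if \eqref{super} is an equality. Otherwise it contributes a term of smaller exponent.

By the definition of $E$, on an arm we have $y\hat\Om\in\cR$ and $\hat N\in\cR^x$. On a core we have $\hat\Om\in\cR$. Moreover, \eqref{size} gives
\begin{equation}\label{errors}
\ex\langle X,Y\rangle<
\begin{cases}2s,&\hat X\in\cN,\ \hat Y\in\cR,\\
2s-2t,&\hat X\in\cN^x,\ \hat Y\in\cR^x.\end{cases}
\end{equation}

\subsection{Straight intervals}
Let $a(t)\in\R^r$ be the ordered list of exponents of the minima, with multiplicities. It is a Lipschitz function of $t$. An open interval of values of $t$ is \emph{straight} if on it
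\begin{itemize}
\item the function $a$ is affine and the flag is constant;
\item the metric on each $\Gr_j$, divided by $L^{2a_j(t)}$, changes only by slow factors, up to and including the endpoints.
\end{itemize}
One basis then serves as a frame on the whole interval. At an endpoint the flag may become coarser, since some depths may become zero.

Fix a flag preserved by $N$, and real weights $A_j$. Put $b=\sum_jA_j\log\|\det\Gr_j\|$, where $\det\Gr_j$ is a generator of the top exterior power of the lattice in $\Gr_j$. Let $A$ act by the weights on the orthogonal splitting. Then $b'=-\tr(A\psi_y)$ and $A'=[\Om,A]$. So \eqref{ode} and \eqref{pair} give
\begin{equation}\label{buse}
-y^2b''=\frac12\sum_{\al=(p,q)}(A_q-A_p)\,y^2\big(\|N_\al\|^2+\|\Om_\al\|^2\big).
\end{equation}
At generic $t$, the left side is the slope of the function $t\mapsto\lim b/\log L$, up to a term of negative exponent.

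\begin{lem}\label{straight}
Apart from finitely many points, $[0,\min(l,t_*)]$ is a finite union of straight intervals. If $t_*<l$ and there is no peak at $t_*$, then some interval $(t_*,t_*+\tau)$ is straight as well.
\end{lem}

\begin{proof}
The function $y^2\|\psi_y\|^2=\frac12y^2\|N\|^2$ is bounded and rational. At generic $t$ it therefore has a limit $\kappa(t)\geq0$, which is piecewise constant. At a point where $a$ is differentiable, equal entries of $a$ have equal derivatives. These are the averages of $-y\psi_y$ on the spaces $\Gr_j$. Hence $|\dot a|^2\leq\kappa$ almost everywhere, where the dot denotes $d/dt$.

Fix $t_0$ and one side of it. Apply \eqref{buse} to the flag at $t_0$, with weights $a(t_0)$. Near $t_0$ we have $\lim b/\log L=a(t_0)\cdot a(t)$. This function is affine on the chosen side. Its slope is at least $t_0\kappa$, since the blocks of $N$ have depth at least $t_0$. The slope equals $t_0\kappa$ under the following condition:
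\begin{itemize}
\item[$(*)$] for the flag at $t_0$, the blocks $y\Om_\al$, and the blocks $yN_\al$ with $d_\al(t_0)>t_0$, have norms of negative exponent on that side of $t_0$.
\end{itemize}
Condition $(*)$ holds if the chosen side lies in $t<t_*$, because there $s<0$. It also holds to the right of $t_*$ when there is no peak at $t_*$. Indeed, by Lemma \ref{rational}, a block violating $(*)$ would have a norm of exponent $0$ at some point with $t=t_*$, and would be a peak.

It follows that $\frac d{dt}|a|^2\geq2t\kappa$ almost everywhere, with equality for $t<t_*$. In each of the cases just listed, integration gives, for $t$ near $t_0$ on the chosen side,
\[
|a(t)-a(t_0)|^2\geq\kappa(t^2-t_0^2)-2\kappa t_0(t-t_0)=\kappa(t-t_0)^2 .
\]
Since $|\dot a|^2\leq\kappa$, the function $a$ is affine there, and $|\dot a|^2=\kappa$.

On a smaller open interval the coincidences among the entries of $a$ do not change, so the flag is constant. The block scalar part of $y\psi_y$ accounts for all of $\kappa$. So its trace-free part on each $\Gr_j$ tends to zero at generic $t$, and has integral $o(\log L)$ against $dy/y$. Thus the interval is straight. Compactness finishes the proof.
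\end{proof}

\subsection{Existence of a peak}

\begin{lem}\label{mono}
Consider an open straight interval of generic values of $t$, on which there are large blocks. Let $s_0(t)$ be the largest of the numbers $\ex\|yN_\al\|$ and $\ex\|y\Om_\al\|$ over the large blocks. Assume that $s_0<0$, and that the maximum is attained throughout by one block, whose size has slope $j\neq0$. Then the energy $2s_0-t$ of this block has nonzero slope, of the same sign as $j$.
\end{lem}

\begin{proof}
In this proof, define $\cR,\cN,\cR^x,\cN^x$ with $s_0$ in place of $s$. Write the size of the block as $s_0+d$. Shrink the interval so that all coincidences among depths hold identically. Let $X$ be the part of $\Om$ of depth $d$, and $Y$ the part of $N$ of depth $d+t$.

We have $\hat N'=[\hat N,\hat\Om]$. By the strict case of \eqref{super}, only the blocks of $N$ of depth $t$ contribute to $y[N,\Om]$ in depth $d+t$, or to $y[N,X]$, modulo $\cN^x$. Lemma \ref{rational} then gives
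\[
y[\hat N,\hat X]\equiv j\hat Y.
\]
In particular $\ex\|yX\|=s_0$, whether the given block belongs to $N$ or to $y\Om$. Likewise $y^2[\hat\Om,\hat X]\in\cN$, so that $y^2\widehat{X'}\equiv(j-1)\,y\hat X$.

Put $f=\|X\|^2=2\tr(X\psi_y)$. By \eqref{ode} and \eqref{pair},
\[
f'=\langle X',\Om\rangle+\langle[N,X],N\rangle .
\]
By \eqref{errors}, $yf'=(j-1)f+j\|Y\|^2$ up to terms of exponent less than $\ex f=2s_0-2t$. Lemma \ref{rational} gives $yf'=(2\dot s_0-2)f$ with the same precision. Therefore
\[
2\dot s_0-1=j\big(1+\|Y\|^2/f\big)+o(1).\qedhere
\]
\end{proof}

\begin{lem}\label{peak}
If $E$ is the supremum of the energies of the large blocks, then there is a peak.
\end{lem}

\begin{proof}
Assume that there is none. Then on some arm there are large blocks whose energies tend to $E$, at values of $t$ tending to some $t_0\leq t_*$. By Lemma \ref{rational}, we may take these values on one side of $t_0$ and different from $t_0$. By Lemma \ref{straight}, a small interval on that side is straight. We may assume that all sizes and $s_0$ are affine on it. Then $2s_0-t\to E$ as $t\to t_0$.

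The size of any large block attaining $s_0$ tends to $0$ at $t_0$, since otherwise it gives a peak at $t_0$. So its size increases away from $t_0$. If $s_0<0$, Lemma \ref{mono} shows that its energy also increases away from $t_0$. The energy then exceeds $E$, which is impossible.

It remains to treat the case $s_0=0$. Then $t_0=t_*$, and the interval lies to the right of $t_*$. Apply \eqref{buse} with the weights $\dot a$. Up to terms of negative exponent,
\[
\frac12\sum_\al\dot d_\al\,y^2\big(\|N_\al\|^2+\|\Om_\al\|^2\big)=|\dot a|^2\leq y^2\|\psi_y\|^2=\frac12\sum_\al y^2\|N_\al\|^2 .
\]
With the same precision, therefore,
\begin{equation}\label{active}
\sum_\al(\dot d_\al-1)\,\|yN_\al\|^2+\sum_\al\dot d_\al\,\|y\Om_\al\|^2\leq0 .
\end{equation}
A block whose norm in \eqref{active} has exponent $0$ has size $d_\al-t$ in the first sum, and $d_\al$ in the second. This size is nonnegative and tends to $0$ at $t_*$. The coefficient of the block is the slope of its size. So the coefficient is nonnegative, and it is positive if the block is large. At least one such block is large, which contradicts \eqref{active}.
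\end{proof}

\subsection{Choice of frames}
Cover each core by a fixed number of convex coordinate charts: discs on the pieces $P_v$, and rectangles of slow length on the cylinders. A function on a chart is said to lie in $\cR$ or $\cN$ if the corresponding bounds hold for its supremum norm and for the $L^2$ norm of its differential.

\begin{lem}\label{frames}
On each chart, and on the closure of each straight interval in $[0,t_*]$, there is a frame in which $G\in\cR$ at all points. On an arm we then also have $yG'\in\cR$ and $N\in\cR^x$. The matrix relating two such frames at a common point lies in $\cR$.
\end{lem}

\begin{proof}
We have $dG=G\hat\Om$. We argue by induction on the distance of a block from the diagonal.

On a chart, choose the frame so that $G$ is bounded at one point. The induction hypothesis gives $\ex\|dG_\al\|_{L^2}\leq\la_\al$. We also have $\|dG_\al\|_{\infty}=L^{O(1)}$ by \eqref{schwarz}. On a convex plane domain, the potential estimate for a function by its gradient gives
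\begin{equation}\label{sob}
\operatorname{osc}f\leq C\Big(\|df\|_{L^2}\sqrt{\log(1/\varrho)}+\varrho\,\|df\|_\infty\Big),\qquad 0<\varrho<\tfrac12 .
\end{equation}
For our charts the constant $C$ is slow. Taking for $\varrho$ a large negative power of $L$, we get $\ex\|G_\al\|_\infty\leq\la_\al$.

On a straight interval, the induction hypothesis gives $\ex(yG_\al')\leq\la_\al(t)$. The function $\la_\al(t)$ is monotone. By an integral change of frame in block $\al$, make $G_\al$ bounded at the endpoint where $\la_\al$ is smallest. This does not affect the blocks already treated. Integrating from that endpoint gives $\ex G_\al\leq\la_\al(t)$.

Finally, $N=G\hat NG^{-1}$. A change of frame has the form $G_1BG_2^{-1}$, with $B$ block diagonal and slow.
\end{proof}

\section{Variation of the monodromy}\label{sec5}

\begin{prop}\label{nolarge}
There are no large blocks on the cores or on the finite arms.
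\end{prop}

\begin{proof}
Suppose that there is one. Its energy exceeds $-2C_0-1$. Let $E$ be the supremum of the energies of the large blocks on all cores and arms, including the cusps. Then $t_*<T$, and there is a peak by Lemma \ref{peak}.

Cut each arm with $l>t_*$ at $y=L^{t_*+\tau}$, where $\tau>0$ is a small constant. Call the remaining compact surface $\Sigma^\circ$. For a closed $\End V$-valued form $\eta$ on $\Sigma^\circ$, (H2) and Stokes' theorem give
\begin{equation}\label{stokes}
\int_{\Sigma^\circ}\tr(\eta\wedge*\psi)=-\int_{\partial\Sigma^\circ}\tr(K\eta).
\end{equation}
We construct a form $\eta$ for which the left side has exponent at least $E$ and the right side has exponent less than $E$.

\vskip1mm
\noindent{\bf Step 1. The cocycle.} The local system is given by the integral transition matrices $g$ between our finitely many frames. Apply to them the derivation $D$ of Lemma \ref{deriv}. The matrices $Dg\,g^{-1}$ form a cocycle. Suppose that we have matrix functions $Z$, one in each frame, with
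\begin{equation}\label{trans}
Z_1=gZ_2g^{-1}+Dg\,g^{-1}.
\end{equation}
Then the forms $dZ$ glue to a closed form $\eta$.

If $g\in\cR$ is integral, then $Dg\equiv\La g$. Indeed, a block with $\la_\al=0$ has slow entries, which $D$ kills exactly. For the other blocks use Lemma \ref{deriv}(1). For the same reason, $DN\equiv\La N$ at every point of an arm with $t\leq t_*$.

Our candidate is
\[
Z=\La(G)\,G^{-1}.
\]
It does not change if $G$ is multiplied on the right by a block diagonal matrix. So by \eqref{leibniz} it satisfies \eqref{trans} modulo $\cN$.

\vskip1mm
\noindent{\bf Step 2. Arms, for $t\leq t_*$.} Subdivide the straight intervals so that, in the interior of each, all values of $t$ are generic and each $\la_\al$ is affine. Cut each interval at its middle. On each half, let $\La_0$ be the operator $\La$ at the adjacent endpoint, and put $Z=\La_0(G)G^{-1}$. Extend $Z$ in $x$ by
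\[
Z(x,y)=D(e^{xN})\,e^{-xN}+e^{xN}Z(y)\,e^{-xN},
\]
where $x$ is treated as a constant for $D$. This respects \eqref{trans} around the cylinder. At $x=0$ it gives $\eta_x=DN+[N,Z]$ and $\eta_y=Z'$.

We claim that $\La_0G\equiv\La G$ and $\La_0(yG')\equiv\La(yG')$ at all points. There is nothing to prove at the endpoint, or for a block with $\la_\al$ constant. Suppose that $\la_\al$ is not constant. It is then positive in the interior, and it suffices to show that $\ex G_\al<\la_\al$ there.

If this fails, equality holds on the whole interval. By Lemma \ref{rational} and the strict case of \eqref{super}, both $yG_\al'$ and $y\hat\Om_\al$ then have exponent $\la_\al$. So $y\Om_\al$ is a large block of constant energy $E$ and nonconstant size. This contradicts Lemma \ref{mono}, and proves the claim.

By \eqref{leibniz} we conclude that
\[
\hat\eta_x\equiv\La\hat N,\qquad y\hat\eta_y\equiv\La(y\hat\Om).
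\]
By \eqref{pair} and \eqref{errors}, the density of $2\tr(\eta\wedge*\psi)$ with respect to $dx\,dy/y$ is
\begin{equation}\label{density}
\sum_\al\la(d_\al-t)\,y\|N_\al\|^2+\sum_\al\la(d_\al)\,y\|\Om_\al\|^2,
\end{equation}
up to an error of exponent less than $E$. The total measure is slow, so the integral of the error also has exponent less than $E$.

The function $Z$ jumps along finitely many circles: the subdivision circles, and the middle circles of the uncut cylinders. By Step 1 and the claim, each jump $J$ lies in $\cN$. We read $\eta$ as a current, for which \eqref{stokes} remains valid. A jump contributes $\frac12\langle J,\Om\rangle$ to the left side. This has exponent less than $2s-t=E$.

\vskip1mm
\noindent{\bf Step 3. Cores.} On each chart take $Z=\La(G)G^{-1}$. On the overlap with an arm take the function constructed on the arm. Glue these functions with a partition of unity, using the rule \eqref{trans}. Their differences lie in $\cN$. Hence $\hat\eta\equiv\La\hat\Om$ in $L^2$. The integral of $2\tr(\eta\wedge*\psi)$ over the core is therefore
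\begin{equation}\label{coreint}
\sum_\al\la_\al\|\Om_\al\|^2_{L^2},
\end{equation}
up to an error of exponent less than $E$.

\vskip1mm
\noindent{\bf Step 4. Arms, for $t_*\leq t\leq t_*+\tau$.} Keep the flag, the frame, the depths and the operator $\La$ fixed at their values at $t_*$, and define $Z$ as in Step 2. Since $s(t_*)=0$, the operator $\La$ on $\cR$ multiplies each block by its depth. So it is an exact derivation, and \eqref{leibniz} is an equality. It follows that
\[
\eta_y=\sum_\al d_\al\Om_\al,\qquad \eta_x=\sum_\al(d_\al-t_*)N_\al+R .
\]
Here $R$ is a constant matrix which lies in $\cN^x$ at $t_*$. Thus $\ex\|R\|<-t_*$ at $t_*$. By \eqref{schwarz}, we have $\ex\|R\|<-t_*-\tau$ on the whole interval if $\tau$ is small.

The density is again a sum of nonnegative terms as in \eqref{density}, plus an error of exponent less than $E$. On the boundary circle, $\ex\|\eta_x\|\leq-t_*-\tau$. Since $K$ is bounded, the right side of \eqref{stokes} has exponent less than $E$.

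\vskip1mm
\noindent{\bf Step 5. Conclusion.} Up to an error of exponent less than $E$, the left side of \eqref{stokes} is a sum of nonnegative terms. A peak on a core gives a term of exponent $E$ in \eqref{coreint}. By Lemma \ref{rational}, a peak on an arm gives a term of exponent $E$ in \eqref{density}, on an interval of length at least $cy$. In both cases the coefficient $\la$ is the size of the peak, which is positive. So the left side of \eqref{stokes} has exponent at least $E$, contradicting Step 4.
\end{proof}

\section{Shortening of the cylinders, and proof of the main theorems}\label{sec6}

\subsection{A linear relation among the cylinders}
By Proposition \ref{nolarge}, Lemmas \ref{straight} and \ref{frames} apply to the cores and finite arms with $E$ as negative as we wish. Then all $\la_\al$ vanish. So there are finitely many frames in which $G$, $N$ and all transition matrices are slow.

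\begin{lem}\label{delta}
There are flat sections $\delta_v$ of $\End V$ on the cores, and real numbers $\ell_e'$ attached to the long cylinders, with the following properties.
\begin{enumerate}
\item The differences $\ell_e'-\ell_e$ are slow.
\item If $e$ runs from the core $v$ to the core $w$, then $\delta_w=\delta_v+\ell_e'N_e$ along $e$.
\item The norm $\|\delta_v\|$ is bounded on the core $v$, on the adjacent two thirds of the long cylinders, and on the entire adjacent cusps.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the following conditions on matrices $\delta_v$ and real numbers $\ell_e'$:
\begin{itemize}
\item $\delta_v$ commutes with the monodromy of the core $v$;
\item $\delta_v$ lowers each of the finitely many flags on $v$ and on its finite arms;
\item the relations (2) hold.
\end{itemize}
They form a homogeneous real linear system of fixed size, with slow integer coefficients.

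Take for $\delta_v$ the value of $2K$ at a point of the core, and take $\ell_e'=\ell_e$. We claim that this solves the system up to slow errors. The blocks of $K$ and $\psi$ of depth at most $0$ have slow entries, by \eqref{size}. On a core, the other blocks of $\psi$ are slow in $L^2$, by Proposition \ref{nolarge}. So (H2) and \eqref{sob} show that $K$ has slow oscillation on each chart.

On a finite arm, $N^*$ has blocks of depth at most $0$ and norm $O(1/y)$. So $yN^*$ has slow entries. Integrating $2K'=N+N^*$, we find that $2K(y)-yN$ is constant up to a slow matrix. Also, $yN$ lowers the flag for $t>0$ and is slow for $t=0$. These facts give the first two conditions up to slow errors. Comparing the two arms of $e$ at their common end gives the third.

By Cramer's rule, there is an exact solution at slow distance from this approximate one. It satisfies (1) and (2).

At a point of a finite arm with $t>0$, the endomorphism $\delta_v+yN$ lowers the flag and differs from $2K$ by a slow matrix. A slow block of positive depth has norm tending to zero. So $\|\delta_v+yN\|\leq2\|K\|+o(1)$, and $\delta_v$ is bounded there. For $t=0$ the same argument applies to $\delta_v$ itself. Beyond the middle of a long cylinder use (2). On a cusp, $\log\|\delta_v\|$ is subharmonic by (H3), and is at most $C\log(2+y)$. So it is bounded by its maximum on the boundary circle.
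\end{proof}

\subsection{Proof of Theorem \ref{traces}}\label{secshort}
Return to the exact variations on the surfaces $P^+$. Fix a small constant $\sigma>0$. On the pieces belonging to the core $v$, replace the Hodge filtration $F$ by $e^{-i\sigma\delta_v}F$.

Since $\delta_v$ is flat, the new filtration is holomorphic, horizontal and equivariant for the same monodromy. By Lemma \ref{delta}(3), $e^{-i\sigma\delta_v}$ is uniformly close to the identity in the Hodge norm. So the new filtration still lies in the period domain, and defines a variation.

Give each long cylinder the length $\tilde\ell_e=\ell_e-\sigma\ell_e'$, and keep the other lengths. On the old cylinder, the period maps $F_v$ and $F_w$ are both close to $e^{zN}F_0$. On the new cylinder the two period maps are
\[
e^{-i\sigma\delta_v}F_v(z)\qquad\text{and}\qquad e^{-i\sigma\delta_w}F_w(z+i\sigma\ell_e').
\]
The matrices $\delta_v$ and $\delta_w$ commute with $N$. So by Lemma \ref{delta}(2), both maps are close to $e^{-i\sigma\delta_v}e^{zN}F_0$.

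The new middle third lies at distance at least $c\,\ell_e$ from the edges of the domains of $F_v$ and $F_w$. The estimates in the proof of Lemma \ref{model} therefore bound the new discrepancy by
\[
L^{O(1)}\varepsilon(L)+\exp(-L^{c'}),\qquad c'>0.
\]
On the other cylinders, the discrepancy is multiplied by at most a constant.

The new maximal length is $\tilde L=(1-\sigma+o(1))L$. Since
\[
\varepsilon(\tilde L)/\varepsilon(L)\geq\exp\big(\sigma(\log L)^2\big),
\]
the new discrepancies are less than $\varepsilon(\tilde L)$. So the new lengths are admissible. This contradicts the choice of $L$, and proves Theorem \ref{traces}. \qed

\subsection{Finiteness of braid orbits}

\begin{thm}\label{final}
For every $n$, the matrices $S\in U_n(\Z)$ such that $(\bu,S)$ is of Hodge type for some $\bu$ form finitely many braid orbits.
\end{thm}

\begin{proof}
We may assume that $n\geq2$. Suppose that $(\bu_k,S_k)$ are pairs of Hodge type in pairwise distinct braid orbits. The Deligne--Mumford space $\overline{\mathcal M}_{0,n+1}$ is compact. So, after passing to a subsequence, the surfaces $\C_{\bu_k}$ are plumbings of a convergent sequence of nodal curves. Choose the plumbing angles in a bounded interval and absorb them into the compact pieces. Along a further subsequence, the $\C_{\bu_k}$ form a degenerating sequence.

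Fix a distinguished system of paths on the underlying topological surface, and transport it to each $\C_{\bu_k}$. The corresponding matrix $S_k'$ lies in the braid orbit of $S_k$. The semisimplified Picard--Lefschetz system preserves a lattice and carries a variation. By Theorem \ref{traces} and \eqref{PL}, the entries of $S_k'$ are bounded. They are integers, so two of the matrices $S_k'$ coincide. This is a contradiction.
\end{proof}

Theorems \ref{thA} and \ref{thB} follow from Theorem \ref{final}, by Propositions \ref{ttHodge} and \ref{tameHodge}.

\vskip2mm
\noindent{\bf Open question. }Is there an explicit function of $n$ which bounds the entries of some representative of every regular integral braid orbit?

\end{document}
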